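\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}

\title{Geometric Manin's Conjecture in Large Characteristic}
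\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that reduction modulo a large prime does not change the set of dominant families of rational curves on a smooth Fano variety. The bound on the prime is independent of the degree of the curves. It follows that Burke and Jovinelly's classification of very free curves holds for every smooth Fano threefold of sufficiently large characteristic. In any dimension, we obtain Geometric Manin's Conjecture for almost all reductions of a smooth Fano variety.
\end{abstract}

\maketitle

\section{Introduction}

Rational curves on a Fano variety over $\mathbb{F}_q$ are its $\mathbb{F}_q(t)$-points. To count them one first needs to know the irreducible components of their moduli spaces, in one characteristic and in all degrees at once. However, most of what is known about these components concerns complex varieties. Spreading out transfers such results to characteristic $p$ only when $p$ is large compared to the degree of the curves. In this paper, we remove the dependence on the degree.

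We write $\Mor(\PP^1,X,\alpha)$ for the scheme of maps $R:\PP^1\to X$ of numerical class $\alpha$. Such a map is \emph{free} if $R^*T_X$ is globally generated and \emph{very free} if $R^*T_X$ is ample. Burke and Jovinelly \cite[Theorem~1.1]{BJ} classified the families of very free curves on complex Fano threefolds. Our first result extends their theorem to all but finitely many characteristics.

\begin{thm}\label{thm:threefolds}
There is an integer $p_0$ with the following property. Let $X$ be any smooth Fano threefold over an algebraically closed field of characteristic $p\geq p_0$, and let $\alpha\in N_1(X)_\ZZ$.
\begin{enumerate}
\item Every dominant component of $\Mor(\PP^1,X,\alpha)$ contains a free curve.
\item At most one component of $\Mor(\PP^1,X,\alpha)$ contains a very free curve.
\item Unless $X$ is a product of $\PP^1$ and a del Pezzo surface, such a component exists precisely when $\alpha\in\Nef_1(X)\setminus\partial\NE(X)$ and $-K_X\cdot\alpha\geq4$.
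\end{enumerate}
\end{thm}

Some primes must be excluded. For example, in characteristic $3$ the Fermat quartic threefold is covered by lines, and these are not free. Our argument does not give an explicit value of $p_0$.

\subsection{Geometric Manin's Conjecture}
Following heuristics of Batyrev, Lehmann and Tanimoto \cite{LT19,LT26} single out the \emph{Manin components} of $\Mor(\PP^1,X)$, which should account for the main term in Manin's Conjecture. Geometric Manin's Conjecture predicts that every sufficiently positive class has exactly $|\Br(X)|$ of them.

Suppose $\alpha$ is interior to $\Nef_1(X)$. We call a component of $\Mor(\PP^1,X,\alpha)$ \emph{Manin} if its general member is free and the evaluation map $R\mapsto R(0)$ has irreducible general fiber. Over $\CC$ this agrees with the definition by Fujita invariants; see Remark \ref{rem:manin}.

Let $A\subset\CC$ be a finitely generated ring and put $B=\Spec A$. Let $\cX\to B$ be a smooth projective family of Fano varieties. We write $X_\CC$ for its complex fiber and $X_b$ for its fiber over a geometric point $b$.

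\begin{thm}\label{thm:GMC}
After replacing $B$ by a dense open subset, the following holds for each geometric point $b$. There is a class $\tau$ interior to $\Nef_1(X_b)$ such that $\Mor(\PP^1,X_b,\alpha)$ has exactly $|\Br(X_\CC)|$ Manin components for every integral $\alpha\in\tau+\Nef_1(X_b)$.
\end{thm}

In particular, this applies to all but finitely many reductions of any smooth Fano variety over a number field.

\subsection{Main Results}
Both statements rest on a comparison which holds for every curve class. After shrinking $B$, a choice of specialization identifies $N_1(X_\CC)$ with $N_1(X_b)$.

\begin{thm}\label{thm:main}
After replacing $B$ by a dense open subset, the following holds for each geometric point $b$.
\begin{enumerate}
\item Every dominant component of $\Mor(\PP^1,X_b)$ contains a free curve. In particular, it is generically smooth of the expected dimension.
\item For every $\alpha$, lifting free curves to characteristic $0$ gives a bijection between the dominant components of $\Mor(\PP^1,X_b,\alpha)$ and those of $\Mor(\PP^1,X_\CC,\alpha)$.
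\item This bijection preserves very freeness of the general member and the number of components of the general fiber of the evaluation map.
\end{enumerate}
\end{thm}

The main step is a Movable Bend-and-Break theorem whose threshold does not depend on the characteristic.

\begin{thm}\label{thm:MBB}
There is an integer $d_0$ such that, after shrinking $B$, the following holds for each geometric point $b$. Every dominant component of $\Mor(\PP^1,X_b)$ of anticanonical degree greater than $d_0$ degenerates, in the space of stable maps, to a union of two nonconstant free curves.
\end{thm}

When the degree exceeds $p$, generic smoothness is unavailable. We therefore use only dimension counts in characteristic $p$. They show that a family which does not break has, among its limits, a family of \emph{bounded} complexity which does not break either and which has nearly the expected dimension. For large $p$ this would produce a similar family over $\CC$. Most of the paper is devoted to showing that no such complex family exists (Theorem \ref{thm:neck}). The difficulty is that the family is an arbitrary subvariety of $\Mor(\PP^1,X_\CC)$, rather than a component.

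\subsection{Outline}
Section \ref{sec:background} fixes notation and states Theorem \ref{thm:neck}. Section \ref{sec:limits} constructs limits of families of curves in any characteristic. Sections \ref{sec:saturated} and \ref{sec:necks} prove Theorem \ref{thm:neck}. Section \ref{sec:MBB} proves Theorem \ref{thm:MBB}, and Section \ref{sec:comparison} deduces Theorems \ref{thm:main} and \ref{thm:threefolds}. Finally, Section \ref{sec:count} counts Manin components and proves Theorem \ref{thm:GMC}.

\subsection{History}
Harris, Roth, and Starr \cite{HRS} studied spaces of rational curves by breaking curves into pieces of low degree. Over $\CC$, this strategy was carried out for del Pezzo surfaces by Testa \cite{Testa}. For Fano threefolds, Movable Bend-and-Break is due to Beheshti, Lehmann, Riedl, and Tanimoto \cite{BLRT22}, and the classification is due to Burke and Jovinelly \cite{BJ}. Our proof of Theorem \ref{thm:threefolds} uses their classification.

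In positive characteristic, the closest earlier work is \cite{BLRT23}, which treats del Pezzo surfaces for explicit primes. We follow it in proving separability by induction on the degree and in comparing components by specialization. Other results concern hypersurfaces of low degree \cite{BS,Kit}. See \cite{LT26} for a survey.

Several of our tools come from elsewhere. The monoid of components appears in \cite{LT22}. The patching in Section \ref{sec:saturated} is a form of the gluing of sprays in Oka theory \cite{For}, and Claim \ref{claim:model} adapts Drinfeld's local model of an arc space \cite{Dri}. Proposition \ref{prop:graft} follows the grafting method of Taubes, Donaldson \cite{Don}, and Gournay \cite{Gou}. Closely related results on approximation and on one-cycles of rationally connected varieties were recently obtained in \cite{DGX,HW,TX}. We include a proof because we must graft curves from one prescribed family.

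\section{Background and Notation}\label{sec:background}

Let $X$ be a smooth Fano variety of dimension $n$ over an algebraically closed field. Embed it in $\PP^N$ so that $\mathcal{O}(1)=-\kappa K_X$. The \emph{degree} of a curve is its anticanonical degree. The lattice $N_1(X)_\ZZ$ is the dual of the Picard group, and $\Nef_1(X)$ is dual to the cone of effective divisors.

Fix a coordinate $z$ on $\PP^1$, and let $\Aff$ be the group of substitutions $z\mapsto rz+c$. A \emph{family} is an irreducible subvariety $F\subset\Mor(\PP^1,X)$, which we freely replace by its closure or by a dense open subset. It is \emph{dominant} if $R\mapsto R(z)$ is dominant for general $z$. Its \emph{deficiency} is
\[
\df F=\deg F-\dim F,
\]
where $\deg F$ is the degree of its members.

Let $Q_e$ be the projective scheme of nonzero tuples $P=(P_0,\dots,P_N)$, up to scalar, of polynomials of degree at most $e$ which satisfy the equations of $X$. Removing common factors gives a map $[P]:\PP^1\to X$. A \emph{base point} of $P$ is a common zero of the $P_i$ in $\mathbb{A}^1$. For $x\in X$ with lift $\hat x$ to the affine cone, put $Q_e(x)=\{P: P(0)=\hat x\}$.

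A family $F$ of degree $d$ lies in $Q_{\kappa d}$, and we write $\Deg F$ for the projective degree of its closure. The scheme $Q_{\kappa d}$ is cut out by equations of bounded degree. By B\'ezout's theorem,
\begin{equation}\label{eq:bezout}
\text{each component of a linear section of $Q_{\kappa d}$ has degree at most $C_0^d$.}
\end{equation}
Here $d\geq1$, and $C_0>1$ depends only on $N$, $\kappa$, and the degrees of the equations of $X$.

\begin{defn}
Let $\widehat F$ be the closure of $\Aff\cdot F$ in $Q_e$, where $e=\kappa\deg F$. The set of \emph{limits} of $F$ is $\cA(F)=\{[P]:P\in\widehat F\}$. The \emph{neck locus} of $F$ is the closed set
\[
Z(F)=\{x\in X: z^j\hat x\in\widehat F\text{ for some }j\geq1\}.
\]
\end{defn}

Thus $Z(F)$ records where a rational tail can be attached in a degeneration of $F$, if we disregard the tail containing $z=\infty$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
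\item If $c$ is a base point of $P\in\widehat F$, then $[P](c)\in Z(F)$. Hence $P\mapsto[P]$ is finite-to-one on $\widehat F\cap Q_e(x)$ whenever $x\notin Z(F)$.
\item The set $\cA(F)$ is closed in $\Mor(\PP^1,X)$. For each family $G\subset\cA(F)$ we have $\cA(G)\subset\cA(F)$ and $Z(G)\subset Z(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), let $r\to0$ in $P(c+rz)$. For (2), note that the set of $P'\in Q_{e'}$ such that $qP'\in\widehat F$ for some nonzero polynomial $q$ of degree at most $e-e'$ is closed and $\Aff$-invariant.
\end{proof}

We call a closed set $Z\subset X$ \emph{$d$-adapted} if, for all $x\notin Z$ and $d'<d$, the maps of degree $d'$ with $R(0)=x$ form a scheme of dimension at most $d'$. In characteristic $0$, the nonfree curves of bounded degree lie in a proper closed subset \cite[II.3.11]{Kol96}. Hence proper $d$-adapted subsets exist for every $d$.

\begin{thm}\label{thm:neck}
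Let $X$ be a smooth complex Fano variety. For every $c$ there is an $L$ such that each dominant family $F$ with $\df F\leq c$ and $\dim F\geq L$ satisfies $Z(F)=X$.
\end{thm}

The bound on the deficiency is needed. Polynomial maps $\mathbb{A}^1\to\mathbb{A}^n\subset\PP^n$ of any fixed degree form a dominant family whose neck locus lies in the hyperplane at infinity.

\section{Limits of Families of Curves}\label{sec:limits}

The characteristic is arbitrary in this section. We first distribute the moduli of a family among several of its limits.

\begin{lem}\label{lem:leaves}
Let $V$ be a family of dimension $v$ whose members send distinct points $z_1,\dots,z_k\in\mathbb{A}^1$ to fixed points $x_1,\dots,x_k$. Let $0\leq a\leq v/k-1$. There are positive integers $m_i$ and a component $W$ of the flat limit as $t\to0$ of
\[
V_t=\big\{\big(P(z_i+t^{m_i}z)\big)_i : P\in V\big\}\subset\textstyle\prod_i Q_e(x_i)
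\]
such that every projection of $W$ has dimension at least $a$. Moreover $\dim W=v$, and $\sum_i\deg[P^i]\leq\deg V$ for all $(P^i)\in W$.
\end{lem}

\begin{proof}
Normalize $P(z_i+z)$ to have constant term $\hat x_i$, and give the coefficients of $z^j$ weight $j$. Adjoin a coordinate $\beta_i=1$ of weight one. This embeds $V$ in a weighted projective space $\PP_i$. Let $\Gamma$ be the closure of $V$ in $\prod\PP_i$, and let $\psi_i$ be the pullback of the ample $\QQ$-divisor $\{\beta_i=0\}$. Each $\psi_i$ is big and nef. Thus $\prod\psi_i^{a_i+1}\cdot\Gamma>0$ for any $a_i\geq a$ with $\sum(a_i+1)=v$.

We remove one factor $\psi_i$ for each $i$ in turn. To do so, intersect with $\{\beta_i=0\}$, or with a general member of a multiple of $\psi_i$ if $\beta_i$ already vanishes. Then keep a component on which the remaining product is positive. We obtain $\Gamma_0\subset\{\beta_1=\dots=\beta_k=0\}$ with $\prod\psi_i^{a_i}\cdot\Gamma_0>0$. All of its projections have dimension at least $a$.

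Choose a divisorial valuation with center $\Gamma_0$. Let $m_i>0$ be the maximum of $-\ord(u)/j$ over all coefficients $u$ on $\PP_i$, where $j$ is the weight of $u$. Rescale so that the $m_i$ are integers. The limits of $(P(z_i+t^{m_i}z))_i$ along arcs transverse to the divisor lie over a dense subset of $\Gamma_0$. Hence some component $W$ has the required projections.

For the last assertion, consider the $e$ zeros of a general linear combination of the entries of $P$. At least $\kappa\deg[P^i]$ of them converge to $z_i$.
\end{proof}

Applying this repeatedly with $k=2$ produces a limit of bounded complexity.

\begin{prop}\label{prop:descent}
There are constants $c_0$ and $L_0$, depending only on $n$, with the following property. Let $F$ be a family, and let $Z\supset Z(F)$ be a $(\deg F)$-adapted set which does not contain all members of $F$. Fix $\epsilon\geq0$ and $L\geq L_0$, and put
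\[
\Phi(F)=\max(\df F,0)+\epsilon\log\Deg F.
\]
Suppose $\dim F\geq L$ and $\Phi(F)\leq(\dim F)/L$. Then there is a family $F'\subset\cA(F)$, with a member not contained in $Z$, such that $L\leq\dim F'\leq3L$ and $\Phi(F')\leq c_0$.
\end{prop}

\begin{proof}
Write $D=\dim F$ and suppose $D>3L$. Choose $R\in F$ and $z_1\neq z_2$ with $x_i=R(z_i)\notin Z$. Let $V$ be a component of the locus in $F$ with these two values. Then $v=\dim V\geq D-2n$ and $\Deg V\leq\Deg F$. Apply Lemma \ref{lem:leaves} with $a=\lfloor v/2\rfloor-1$. Let $W_1$ be the first projection of $W$, and let $W_2$ be a component of a general fiber of $W\to W_1$. Put $F_i=[W_i]\subset\cA(F)$.

By Lemma \ref{lem:basic}, $\dim F_1+\dim F_2=v$, and both $F_i$ consist of nonconstant maps. Their degrees are therefore less than $\deg F$. Since $Z$ is adapted, we get $\df F_i\geq0$ and $\deg F_i\geq a$. It follows that $a\leq\dim F_1\leq\deg F-a$, and so
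\begin{equation}\label{eq:half}
\df F_1+\df F_2\leq\df F+2n,\qquad|\dim F_i-D/2|\leq\Phi(F)+3n+2.
\end{equation}

Each $V_t$ is the image of $V$ under a pair of linear automorphisms. Hence all its bidegrees in the product of projective spaces equal $\Deg V$, and those of $W$ are no larger. This gives $\Deg W_1\cdot\Deg W_2\leq\Deg V$. Moreover $\Deg F_i\leq\Deg W_i$, because multiplication $(q,P')\mapsto qP'$ pulls $\mathcal{O}(1)$ back to $\mathcal{O}(1,1)$. Therefore $\Phi(F_1)+\Phi(F_2)\leq\Phi(F)+2n$.

Replace $F$ by the $F_i$ with the smaller ratio $\Phi/\dim$, and repeat until the dimension is at most $3L$. As long as this ratio is at most $1/10$, one step increases it by $O(n/D)$. By \eqref{eq:half}, the step multiplies $D$ by a factor between $1/3$ and $2/3$. Thus the ratio stays below $1/L+O(n/L)$ throughout, which proves our claim.
\end{proof}

\section{Saturated Families}\label{sec:saturated}

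In Sections \ref{sec:saturated} and \ref{sec:necks} we work over $\CC$, and $\Delta$ denotes a small disc. We will deform a member $R_s$ of a family by allowing $s$ to depend on $z$.

\subsection{Patching}
Let $D^+$ and $D^-$ be closed round discs which cover $\PP^1$ and meet in an annulus, with $\infty\in D^+\setminus D^-$.

\begin{lem}\label{lem:split}
There is an $\epsilon>0$ with the following property. Let $\gamma(z,\eta)\in\CC^n$ be holomorphic for $z\in D^+\cap D^-$ and $|\eta|<r$, with $|\gamma-\eta|\leq\epsilon r$. For each $|\eta_0|\leq\epsilon r$ there are unique holomorphic maps $\eta^\pm:D^\pm\to\CC^n$ of norm at most $r/2$ such that $\eta^+(\infty)=\eta_0$ and $\eta^-=\gamma(z,\eta^+)$ on the annulus. They depend holomorphically on parameters.
\end{lem}

\begin{proof}
Let $\Pi$ be the projection onto the part of the Laurent decomposition which extends to $D^+$ and vanishes at $\infty$. It is bounded in the supremum norm. We must solve $\eta^+=\eta_0-\Pi(\gamma(z,\eta^+)-\eta^+)$, and the right side is a contraction by Cauchy's estimates.
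\end{proof}

A \emph{degeneration} is a holomorphic family $P(z;t,s)\in Q_e$, for $(t,s)\in\Delta\times\Delta^l$, of the following kind. For $t\neq0$ it is a family of maps $f_{t,s}$. For $t=0$ it defines a family of maps $R_s=f_{0,s}$, of possibly smaller degree, such that $s\mapsto R_s(z)$ is a submersion for general $z$.

We obtain degenerations from curve selection with parameters. Let $T$ be a subvariety of an irreducible variety $\Gamma$, and let $\Gamma^\circ\subset\Gamma$ be a dense open set. Near a general point of $T$, there is a holomorphic map $\Delta\times\Delta^l\to\Gamma$ which parameterizes $T$ at $t=0$ and lands in $\Gamma^\circ$ for $t\neq0$. To see this, take a divisor over $T$ on a resolution of $\Gamma$, together with a local section of its map to $T$.

Given a degeneration, let $a^\pm(z,\theta)\in\CC^l$ be holomorphic for $z\in D^\pm$ and zero for $\theta=0$. Shrink the annulus so that it contains no base point of $P(\cdot\,;0,s)$, and so that $s\mapsto R_s(z)$ is a local isomorphism there along a fixed subspace $\CC^n\subset\CC^l$. Lemma \ref{lem:split} gives unique small $\eta^\pm$ with $\eta^+(\infty)=0$ and
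\begin{equation}\label{eq:patch}
f_{t,\,s+a^++\eta^+}(z)=f_{t,\,s+a^-+\eta^-}(z)\qquad\text{for }z\in D^+\cap D^-.
\end{equation}
The two sides glue to a map $f_{t,s,\theta}:\PP^1\to X$ with $f_{t,s,0}=f_{t,s}$. On the annulus it is holomorphic in all variables, including at $t=0$.

\subsection{Substitutions}
Let $R$ be a general member of a dominant family $F$. Let $\cG\subset R^*T_X$ be the subsheaf generated by $T_RF$. A \emph{site} of $R$ is a point of the support of $R^*T_X/\cG$. Since $\deg\cG+n=h^0(\cG)\geq\dim F$, we have
\begin{equation}\label{eq:sites}
\operatorname{length}(R^*T_X/\cG)\leq\df F+n.
\end{equation}

\begin{defn}
A dominant family $F$ is \emph{saturated} if $T_RF=H^0(\cG)$ for general $R$.

A holomorphic deformation $R_\theta$ of $R$ is \emph{$F$-local} if, near each point of $\PP^1$, it has the form $R_{s(z,\theta)}(z)$ for a holomorphic map $s$ to $F$ with $s(z,0)=R$. It is an \emph{$F$-substitution} if it has this form on each of two discs $D^\pm$.
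\end{defn}

By the implicit function theorem, every deformation has this form on a closed disc which contains no site.

\begin{lem}\label{lem:local}
If $F$ is saturated and $R\in F$ is general, then every $F$-local deformation of $R$ lies in $F$.
\end{lem}

\begin{proof}
The fibers of the map $(z,s)\mapsto(z,R_s(z))$ define a foliation on $\PP^1\times F$. It is regular in codimension one, and hence along $\PP^1\times\{R\}$. Near each point of this curve, the map therefore factors through a submersion onto a local leaf space $Y$. Here $Y$ is smooth over $\PP^1$, it is \'etale over $\PP^1\times X$ at the general point of the curve, and $T_{Y/\PP^1}$ restricts to $\cG$. Every $F$-local deformation lifts to $Y$.

Suppose that a one-parameter $F$-local deformation agrees with an arc in $F$ modulo $\theta^j$. Their lifts then agree modulo $\theta^j$. Thus their difference in order $j$ lies in $H^0(\cG)=T_RF$, and we can correct the arc to agree modulo $\theta^{j+1}$. The lemma follows by induction.
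\end{proof}

\begin{lem}\label{lem:subst}
Let $F$ be saturated and $\Aff$-invariant, and let $G\subset\cA(F)$ be a dominant family. Then every $G$-substitution of a general member of $G$ lies in $\cA(F)$.
\end{lem}

\begin{proof}
Choose a degeneration in which $R_s$ parameterizes $G$ and the $f_{t,s}$, for $t\neq0$, are general in $F$. The substitution $R_\theta$ provides functions $a^\pm$ for which $\eta^\pm=0$ solves \eqref{eq:patch} at $t=0$. For $t\neq0$ the deformation $\theta\mapsto f_{t,s,\theta}$ is $F$-local, so it lies in $F$. It converges to $R_\theta$ on the annulus as $t\to0$. Hence $R_\theta\in\cA(F)$.
\end{proof}

Since $\cA(F)$ is Zariski closed, the conclusion extends to every holomorphic family of maps over a connected manifold which is a $G$-substitution near one parameter.

We now reduce Theorem \ref{thm:neck} to the saturated case. The point is that a bounded number of equations cannot constrain many independent limits.

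\begin{prop}\label{prop:saturate}
For every $c\geq0$ there is a $c'$ with the following property. Let $F$ be a dominant family of sufficiently large dimension with $\df F\leq c$ and $Z(F)\neq X$. Then $\cA(F)$ contains a saturated, $\Aff$-invariant family $F'$ with $\df F'\leq c'$ and $\dim F'\geq(\dim F)/c'$.
\end{prop}

\begin{proof}
We may assume $F$ is $\Aff$-invariant. Put $k=c+n+1$. A general member of $F$ is a smooth point of $\Mor(\PP^1,X)$, at which $F$ has codimension less than $k$.

Fix $z_1,\dots,z_k$. Let $V\subset F$ be a component of the locus taking the same values at these points as a very general member of $F$. Apply Lemma \ref{lem:leaves} with $a=\lfloor\dim V/k\rfloor-1$. Consider all $k$-tuples of maps which arise as limits of $(P(z_i+t^{m_i}z))_i$ with $P\in F$ and $t\to0$. They form a closed subset of $\Mor(\PP^1,X)^k$. Let $T$ be a component containing the general tuple given by $W$, and let $F_i\subset\cA(F)$ be its projections.

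Each $F_i$ is invariant under scaling of $z$. Its evaluation at $0$ is dominant, because $x_i$ is very general. As in Proposition \ref{prop:descent}, we have $\dim F_i\geq a$, $\deg F_i\geq a$, and $\sum\deg F_i\leq\deg F$. Thus $\df F_i\leq\deg F-ka\leq c+k(n+2)$.

Suppose no $F_i$ is saturated. Near a general point $s_0\in T$, curve selection gives maps $f_{t,s}\in F$ such that each $f_{t,s}(z_i+t^{m_i}w)$ is a degeneration to $R^i_s(w)$, where $(R^i_s)_i$ parameterizes $T$. Here the $m_i$ may have been multiplied by a common factor. Choose $\xi_i\in H^0(\cG_i)\setminus TF_i$ at $R^i_{s_0}$, and let $D^-$ be a small disc about a general point of the $w$-line. On $D^+$, the section $\xi_i$ is the image of a holomorphic function $a_i(w)$ with values in $T_{s_0}T$. After subtracting a constant, we may assume $a_i(\infty)=0$.

Apply \eqref{eq:patch} with $a^+=\theta_ia_i$ and $a^-=0$, successively for $i=1,\dots,k$. Since $a^+$ and $\eta^+$ vanish at $w=\infty$, the $i$th step does not change the other limits. We obtain maps $f_{t,\theta}$ with $f_{t,0}=f_{t,s_0}$. The $i$th limit of $f_{t,\theta}$ is a deformation $R^i_{\theta_i}$ with derivative $\xi_i$.

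The map $(t,\theta)\mapsto f_{t,\theta}\in Q_e$ is meromorphic across $t=0$. Indeed, a rational map of bounded degree is determined by linear equations in its values on an annulus. Hence the closure of $\{(t,\theta):t\neq0,\ f_{t,\theta}\in F\}$ is analytic. By the bound on the codimension of $F$, it has a component of dimension at least two containing $\{\theta=0\}$. This component meets $\{t=0\}$ in a set of positive dimension through the origin. Along that set $(R^i_{\theta_i})_i$ lies in $T$, and some $\theta_i$ is nonconstant. Thus $\xi_i\in TF_i$, a contradiction.

Let $F'$ be a saturated $F_i$. Translation is $F'$-local, since $z+\theta=(1+\theta/z)z$ and $0$ is not a site. By Lemma \ref{lem:local}, $F'$ is $\Aff$-invariant.
\end{proof}

\section{Existence of Necks}\label{sec:necks}

We prove Theorem \ref{thm:neck} in three steps. First, we find multiple covers of a large family $G$ among the limits of $F$. Second, we degenerate $G$ so that one tail appears, possibly at a special point of $X$. Third, we show that after a ramified cover part of this tail moves freely along the curve.

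\subsection{Multiple Covers}
Let $c_0$ be the constant of Proposition \ref{prop:descent}.

\begin{prop}\label{prop:covers}
Fix $c$, $K$, and $L\geq L_0$. Let $F$ be saturated and $\Aff$-invariant, with $\df F\leq c$ and $Z(F)\neq X$. If $\dim F$ is large enough, there is a dominant $\Aff$-invariant family $G$ with $\df G\leq c_0$ and $\dim G\geq L$ such that $R(z^k)\in\cA(F)$ for all $R\in G$ and $1\leq k\leq K$.
\end{prop}

\begin{proof}
Put $d=\deg F$ and $e=\kappa d$. Implied constants depend only on $X$ and $c$. Let $R\in F$ be general and put $x=R(0)$. Let $V$ be a component through $R$ of the space of maps which send $0$ to $x$ and agree with $R$ to order $2(c+n)+1$ at each site. Recall Tougeron's form of Newton's lemma \cite{Tou}: an approximate solution modulo $zJ^2$, where $J$ is a maximal Jacobian minor, lifts to an exact one. Together with \eqref{eq:sites}, it shows that deformations of $R$ within $V$ are $F$-local. Thus $V\subset F$. Moreover $\dim V\geq d-O(1)$, and $\Deg V\leq C_0^d$ by \eqref{eq:bezout}.

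Let $\mathcal{C}\subset\widehat F\cap Q_e(x)$ be a component of the flat limit of $\{P(tz):P\in V\}$. It is an affine cone of dimension $\delta\geq d-O(1)$ and degree at most $C_0^d$. Its coordinate ring is graded by giving the coefficients of $z^j$ weight $j$. Let $H(T)$ be its Hilbert series. Let $\mathcal{C}_m\subset\mathcal{C}$ be the locus of polynomials in $z^m$, and put $\delta_m=\dim\mathcal{C}_m$. Since $x$ is general, Lemma \ref{lem:basic} gives $\delta_m\leq\lfloor d/m\rfloor$. Let $\Lambda$ denote von Mangoldt's function.

\begin{claim}
We have $\sum_m\Lambda(m)\,\delta_m\geq\log d!-O(d)$.
\end{claim}

\begin{proof}
Let $\zeta$ be a primitive $m$th root of unity. Multiply $H$ by one factor $1-T^j$ for each coordinate whose weight $j$ is not divisible by $m$. These factors do not vanish at $\zeta$. The product is the alternating sum of the Hilbert series of the Koszul homology of those coordinates, and this homology is supported on $\mathcal{C}_m$. Hence $H$ has a pole of order at most $\delta_m$ at $\zeta$.

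Writing $\phi_m$ for the cyclotomic polynomials, we see that $H(T)(1-T)^\delta\prod_{m\geq2}\phi_m(T)^{\delta_m}$ lies in $\ZZ[T]$. Its value at $T=1$ is positive, and $\log\phi_m(1)=\Lambda(m)$. Therefore $\sum\Lambda(m)\delta_m\geq-\log\omega$, where $\omega=\lim_{T\to1}(1-T)^\delta H(T)$.

To bound $\omega$, degenerate $\mathcal{C}$ to a monomial scheme. Its top-dimensional part consists of at most $C_0^d$ coordinate subspaces, counted with multiplicity. Each contributes the reciprocal of the product of its weights. Every weight occurs at most $N+1$ times, so $\omega\leq C_0^d(N+1)^\delta/\delta!$.
\end{proof}

Since $\log d!=\sum\Lambda(m)\lfloor d/m\rfloor$, the claim gives
\[
\sum_m\Lambda(m)\big(\lfloor d/m\rfloor-\delta_m\big)=O(d).
\]
All terms are nonnegative, and $\sum\Lambda(m)/m$ diverges. Hence for large $d$ there is an $m\geq K$, bounded independently of $d$, with $\delta_m\geq(1-\frac1{2L})\,d/m$.

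Consider the maps $R'$ with $R'(z^m)\in\cA(F)$. As $x$ is general, they have a component $F_m$ with dominant evaluation at $0$ such that $\dim F_m\geq\delta_m$ and $\deg F_m\leq d/m$. It is invariant under scaling. Let $h$ be a polynomial of degree $m$ close to $z^m$. Outside a small disc about $0$, the map $R'\circ h$ is obtained from $R'(\lambda z^m)$ by substituting $\lambda=h(z)/z^m$. That disc contains no site, so $R'\circ h\in\cA(F)$ by Lemma \ref{lem:subst}. Passing to limits, $F_m$ lies in
\[
\mathcal{B}=\{R':R'\circ h\in\cA(F)\text{ for all polynomials $h$ with $1\leq\deg h\leq m$}\}.
\]

The set $\mathcal{B}$ is $\Aff$-invariant and closed under taking limits. Apply Proposition \ref{prop:descent} to $F_m$ with $\epsilon=0$, choosing $Z$ to contain the curves in all nondominant components of $\mathcal{B}$. Let $G$ be a component of $\mathcal{B}$ containing the resulting family.
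\end{proof}

\subsection{Producing a Tail}

\begin{prop}\label{prop:tail}
There are constants $K$ and $L$, depending only on $X$, with the following property. Let $G$ be a dominant $\Aff$-invariant family with $Z(G)\neq X$, $\df G\leq c_0$, and $\dim G\geq L$. Then there are an integer $1\leq k<K$ and a holomorphic family of tuples $S(z;\mu,\eta)$ in $Q_e$, for $(\mu,\eta)\in\Delta\times\Delta^n$, such that:
\begin{enumerate}
\item $S(0;\mu,\eta)=\mu^ku(\mu,\eta)$, where $u$ is nowhere zero and $\eta\mapsto[u(0,\eta)]$ is a local isomorphism to $X$;
\item the maps $[S(\cdot\,;0,\eta)]$ send a general $z$ onto a set with nonempty interior;
\item near some parameter, $[S]$ is a $G$-substitution of a general member of $G$, with respect to discs centered at $0$ and $\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d=\deg G$ and $e=\kappa d$. We write $C$ for constants depending only on $X$. We first find a degeneration whose tail at $0$ is very deep compared with the loss of dominance on the rest of the curve.

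\begin{claim}\label{claim:deep}
There is a holomorphic family of nonzero tuples $P(z;t,s)$, whose members with $t\neq0$ are general in $G$, and there are integers $a\geq1$ and $A\geq0$ with $Ca\geq(e-C)A$, such that:
\begin{enumerate}
\item[(i)] the sites of these members avoid a fixed disc about $0$;
\item[(ii)] $P(0;t,s)=t^a\hat y(t,s)$, where $\hat y\neq0$ and $s\mapsto[\hat y(0,s)]$ is a submersion;
\item[(iii)] $P(z;0,s)$ vanishes to order at most $C$ at $z=0$;
\item[(iv)] along a general $n$-dimensional slice through a general $s_0$, the Jacobian of $s\mapsto[P(z;t,s)]$ at $s_0$ has norm at least a constant times $|t|^A$, locally uniformly in $z$ outside a finite set.
\end{enumerate}
\end{claim}

\begin{proof}
Fiber $G$ by fixing $R(1)=x$, $R(0)=y$, and the set of sites. For a general member, $0$ is not a site. By \eqref{eq:sites}, a component $V$ of a general fiber has dimension at least $d-C$. On $V$, normalize $P(1)=\hat x$ and write $P(0)=\lambda\hat y$. Compactify $V$ in the weighted projective space of the coefficients of $P(1+z)$, as in Lemma \ref{lem:leaves}, and take the normalization. Choose a prime divisor on which $\lambda$ vanishes, or any divisor at infinity if $\lambda$ is constant.

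Spread this divisor out over the base of the fibration. Take coordinates $(t,s)$ at a general point of it, with the divisor given by $t=0$, and scale $P$ so that $P(\cdot\,;0,s)\neq0$. Then (i) and (ii) hold. After replacing $t$ by a root, there are integers $\ell,a_1\geq0$ with
\[
P(1+t^\ell w;t,s)=t^{a_1}\widetilde P(w;t,s),\qquad\widetilde P(0;0,s)\neq0,
\]
such that $\widetilde P(\cdot\,;0,s)$ represents the point of the compactification. Here $\ell=0$ exactly when the divisor is not at infinity. By our choice of divisor $a\geq a_1$, and $a>0$ if $\ell=0$.

By Lemma \ref{lem:basic}, the maps $\widetilde R_s=[\widetilde P(\cdot\,;0,s)]$ through a fixed general $x$ have at least $d-C$ moduli. Thus $\deg\widetilde R_s\geq d-C$. Counting zeros as in Lemma \ref{lem:leaves} gives (iii). Comparing coefficients in the displayed equation gives $\ell(e-C)\leq a_1\leq\ell e$.

It remains to prove (iv) with $A=C\ell$. This is clear if $\ell=0$. Otherwise, let $\delta_t$ be the Jacobian along the slice, viewed as a section of the pullback of $-K_X$. The $s$-derivatives generate a subsheaf of $\widetilde R_{s_0}^*T_X$ which has colength at most $C$ and is everything at $w=0$. A general slice gives a basis of this subsheaf at $w=0$, at $w=\infty$, and at the base points. Hence $\|\delta_t(1)\|\asymp1$. Also, by Hurwitz's theorem, at least $d-C$ zeros of $\delta_t$ lie within $O(|t|^\ell)$ of $z=1$.

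Now $\delta_t^\kappa$ is represented by a polynomial $\Theta_t$ with $\|\delta_t\|^\kappa\asymp|\Theta_t|/\|P\|$. Thus $|\Theta_t(1)|\asymp|t|^{a_1}$. Factoring $\Theta_t$, we find for general $z$ that
\[
|\Theta_t(z)|\gtrsim|t|^{a_1-\ell\kappa(d-C)}\geq|t|^{\ell\kappa C}.\qedhere
\]
\end{proof}

Next we separate the parameter of the tail from $t$, locally near $z=0$.

\begin{claim}\label{claim:model}
There is a constant $K$, depending only on $X$, with the following property. Near $z=\mu=t=0$ and a general $s_0$, there is a holomorphic map $P'(z;\mu,t,s)$ to the affine cone over $X$, and there is a function $\mu_0(t,s)=t^{a'}\cdot(\text{unit})$ with $a'\geq a/K$, such that $P'=P$ on $\{\mu=\mu_0\}$. Moreover $P'(0;\mu,t,s)=\mu^kt^ju'$ with $1\leq k<K$ and $u'$ nowhere zero.
\end{claim}

\begin{proof}
Fix finitely many systems $E=(E_1,\dots,E_{N-n})$ of homogeneous equations of $X$, each with a maximal Jacobian minor $J$, such that the sets $\{J\neq0\}$ cover $X$. Choose one with $J\neq0$ at $[P(\cdot\,;0,s_0)](0)$. By (iii) and Weierstrass preparation, $J(P)=q\cdot(\text{unit})$, where $q$ is monic in $z$ of degree $N_0\leq C$. Divide to get $P=\bar P+zq^2\rho$ with $\deg\bar P\leq2N_0$. Then $(q,\bar P)$ lies in the variety
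\[
Y=\{(q,\bar P):zq^2\mid E(\bar P),\ \ q\mid J(\bar P)\}.
\]
Only finitely many varieties $Y$ occur.

Stratify $\{\bar P(0)\neq0\}\subset Y$ into smooth pieces. Resolve the closure of each piece, by an isomorphism over that piece, so that the ideal generated by the entries of $\bar P(0)$ becomes locally monomial. These choices depend only on $X$. Our family lies generically in one piece, so it lifts to the corresponding resolution near a general point of $\{t=0\}$. In local coordinates $w_i$ there, $\bar P(0)$ equals $\prod w_i^{k_i}$ times a nonvanishing vector, with $\sum k_i<K$ for a uniform $K$. By (ii), some coordinate $w_1$ with $k=k_1\geq1$ vanishes to order $a'\geq a/K$ in $t$. Put $\mu_0=w_1(t,s)$.

Replace $w_1(t,s)$ by an independent variable $\mu$, keeping the other coordinates and $\rho$. This gives new $(q,\bar P)\in Y$ and a new tuple $P^\flat=\bar P+zq^2\rho$. Let $J^*$ be the adjugate of the chosen square submatrix of the Jacobian at $P^\flat$. We look for $P'=P^\flat+zqJ^*v$, where the correction is made in the corresponding coordinates. Dividing $E(P')=0$ by $zq^2$ gives
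\[
\frac{E(P^\flat)}{zq^2}+\frac{J(P^\flat)}{q}\,v+O(v^2)=0.
\]
Both quotients are holomorphic. On $\{\mu=\mu_0\}$ the first vanishes and the second is a unit. The implicit function theorem now gives $v$. The solution lies on the cone over $X$, because $E$ defines $X$ near its points with $J\neq0$. Finally $P'(0)=\bar P(0)$.
\end{proof}

Choose $L$ so large that $a'>2A$. Take a thin annulus about $0$ which lies in the disc of (i) and avoids the base points and the finite set of (iv). Restrict $s=s_0+\eta$ to a general slice. For $|\mu|<2|\mu_0(t,s_0)|$, the maps $[P']$ and $[P]$ differ by $O(|t|^{a'})$ on the annulus. By (iv), the map $\eta\mapsto[P]$ is invertible there on a ball of radius $r\asymp|t|^A$, and its inverse has Lipschitz constant $O(|t|^{-A})$. The transition between the two families thus differs from the identity by $O(|t|^{a'-A})=o(r)$.

Fix a small $t\neq0$. By Lemma \ref{lem:split}, with the two discs exchanged, we can glue $[P']$ inside to $[P]$ outside and prescribe $\eta=\eta^-(0)$. The transition factor between $P'$ and $P$ defines a line bundle of degree $e$ on $\PP^1$. Trivializing it over the parameters gives the polynomial tuples $S(z;\mu,\eta)$.

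Property (1) follows from (ii) and Claim \ref{claim:model}. Property (2) holds on the annulus, and hence for general $z$. At $(\mu,\eta)=(\mu_0(t,s_0),0)$ we recover $P(\cdot\,;t,s_0)$. The outer part is given by substitution and the inner disc contains no site, so (3) holds.
\end{proof}

\subsection{Moving the Tail}

\begin{proof}[Proof of Theorem \ref{thm:neck}]
Suppose $Z(F)\neq X$ and $\dim F$ is large. By Proposition \ref{prop:saturate}, we may assume $F$ is saturated and $\Aff$-invariant. Take $K$ and $L$ from Proposition \ref{prop:tail}, and take $G$ from Proposition \ref{prop:covers}. Since $Z(G)\subset Z(F)$, we obtain $S$ and $k$ as in Proposition \ref{prop:tail}. By property (3) and Lemma \ref{lem:subst}, the maps $w\mapsto[S(w^{k+1};\mu,\eta)]$ lie in $\cA(F)$. The Zariski closure of the general ones is a dominant family $G'$.

Write $S=\mu^ku+zh$. For small parameters $\nu\neq0$ and $c$, introduce the coordinate $\zeta=\nu/(w-c)$ and substitute
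\[
\mu=\zeta w=\nu+c\zeta.
\]
This is small on the disc $|\zeta|\leq2$, which contains $w=\infty$. There we have
\begin{equation}\label{eq:move}
w^{-k}S(w^{k+1};\zeta w,\eta)=\zeta^k\,u(\zeta w,\eta)+w\,h(w^{k+1};\zeta w,\eta).
\end{equation}
On the annulus $1\leq|\zeta|\leq2$, the function $w=c+\nu/\zeta$ is small. Thus \eqref{eq:move} defines a map to $X$ there which is holomorphic in $(\nu,c)$ and equals $[u(0,\eta)]$ at $\nu=c=0$.

By Lemma \ref{lem:split}, we can glue \eqref{eq:move} on $|\zeta|\leq2$ to the family of constant maps $[u(0,\eta)]$ on $|\zeta|\geq1$. In doing so we replace $\eta$ by functions $\eta^\pm(\zeta)$ with $\eta^+(0)=\eta$. Call the result $T_{\nu,c,\eta}$. By uniqueness, $T_{\nu,0,\eta}=[S(w^{k+1};\nu,\eta)]$. This map has no site in $|\zeta|\geq1$, where it is close to $[u(0,\eta)]$. Hence $T$ is a $G'$-substitution near a general parameter with $c=0$. By Lemma \ref{lem:subst}, $T_{\nu,c,\eta}\in\cA(F)$ for general parameters. For such parameters, the entries of \eqref{eq:move} have no common zero.

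Fix a general $\eta$, a general linear form $\ell$, and a small general $c$. Let $\nu\to0$. Away from finitely many points, $T_{\nu,c,\eta}$ converges to $R=[S(w^{k+1};0,\eta)]$. In the coordinate $\zeta\neq0$, the tuple \eqref{eq:move} converges to
\[
\zeta^k\,u(c\zeta,\eta^+)+c\,h(c^{k+1};c\zeta,\eta^+).
\]
By Rouch\'e's theorem, $\ell$ of this expression has $k\geq1$ zeros in $|\zeta|<1$. None is at $\zeta=0$, because $\ell(S(c^{k+1};0,\eta))\neq0$. Therefore $T_{\nu,c,\eta}$ meets $\{\ell=0\}$ at points $w$ converging to $c$, whereas $R(c)\notin\{\ell=0\}$.

It follows that $c$ is a base point of the limiting tuple. Lemma \ref{lem:basic} gives $R(c)\in Z(F)$. By property (2), these points are Zariski dense in $X$, a contradiction.
\end{proof}

\section{Movable Bend-and-Break}\label{sec:MBB}

We return to the family $\cX\to B$. After shrinking $B$, we may embed $\cX$ in $\PP^N_B$ by a multiple of the anticanonical bundle. Then the constant $C_0$ of \eqref{eq:bezout} is the same for all fibers. Let $L\geq L_0$ be given by Theorem \ref{thm:neck} for $X_\CC$ and $c=c_0$. Call a family $F$ on a geometric fiber \emph{small} if
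\[
L\leq\dim F\leq3L,\qquad\df F\leq c_0,\qquad\Deg F\leq C_0^{c_0L}.
\]

\begin{lem}\label{lem:transfer}
After shrinking $B$, there is a closed set $\mathcal{Z}\subset\cX$, containing no fiber, with the following property. If $x\in X_b\setminus\mathcal{Z}$ lies on a member of a small family $F$, then $x\in Z(F)$.
\end{lem}

\begin{proof}
Small families are subvarieties of bounded degree in finitely many projective spaces. They are therefore parameterized by a scheme of finite type over $B$. After stratifying this scheme, the formation of $\widehat F$ commutes with passage to fibers. Hence the points $x$ which violate the conclusion for some $F$ form a constructible subset of $\cX$. It suffices to show that this subset is not dense in $X_\CC$.

Suppose it is dense. Then there are small families $F_\theta$ on $X_\CC$, parameterized by a variety $T$, whose swept loci $Y_\theta$ cover a dense subset and satisfy $Z(F_\theta)\subsetneq Y_\theta$. Cutting $T$ by general hyperplanes, we may assume $\dim T+\dim Y_\theta=n$. Compactify $T$, and let $\mathcal{Y}\subset\overline T\times X_\CC$ be the closure of the union of the $Y_\theta$. It is irreducible of dimension $n$.

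Let $F$ be the union of the families $\Aff\cdot F_\theta$. It is dominant, with $\df F\leq c_0$ and $\dim F\geq L$. But $Z(F)$ is the image of a proper closed subset of $\mathcal{Y}$. This contradicts Theorem \ref{thm:neck}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MBB} and Theorem \ref{thm:main}(1)]
Put $d_0=L$. Shrink $B$ so that, on every fiber, the nonfree curves of degree at most $d_0$ lie in a proper closed subset. Fix $X=X_b$. Let $M$ be a dominant component of degree $d>d_0$, and put $e=\kappa d$. By induction, every dominant component of smaller degree contains a free curve. Hence there is a proper $d$-adapted set $Z_0\subset X$.

\begin{claim}
There is an integer $0<j<e$ such that $z^j\hat x\in\widehat M$ for every $x\in X$.
\end{claim}

\begin{proof}
Otherwise, the points $x$ with $z^j\hat x\in\widehat M$ for some $0<j<e$ form a proper closed set $Z_1$. Choose a general $R\in M$ and put $x_0=R(\infty)$. Let $F$ be a component through $R$ of the locus in $M$ sending $\infty$ to $x_0$. Then $\dim F\geq d$ and $\Deg F\leq C_0^d$.

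The coefficient of $z^e$ in any element of $\widehat F$ is a multiple of $\hat x_0$. Hence $Z(F)\subset Z_1\cup\{x_0\}$. Apply Proposition \ref{prop:descent} with
\[
Z=Z_0\cup Z_1\cup\{x_0\}\cup\mathcal{Z}_b,\qquad\epsilon=1/(L\log C_0).
\]
We obtain a small family $F'$ with $Z(F')\subset Z$ and with a member not contained in $Z$. This contradicts Lemma \ref{lem:transfer}.
\end{proof}

Consider the conics $uv=\lambda$, and on them the tuples
\[
c_\circ+\sum_{i=1}^{e-j}a_iu^i+\sum_{i=1}^{j}b_iv^i,\qquad c_\circ\neq0,
\]
up to scalar. For $\lambda\neq0$, these are the tuples $u^{-j}P(u)$. Let $\mathcal{W}$ be the closure of the locus where $\lambda\neq0$ and $P\in M$. By the claim, $\mathcal{W}$ contains the constant tuple $\hat x$ over $\lambda=0$ for every $x$. Thus the divisor $\{\lambda=0\}$ has a component on which $[c_\circ]$ dominates $X$. This component has dimension $\dim M\geq d+n$. Let $E$ be a component of its fiber over a general $x\in X$. Then $\dim E\geq d$.

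A general point of $E$ is a pair $(P^1,P^2)\in Q_{e-j}(x)\times Q_j(x)$. Put $R_i=[P^i]$. A corresponding stable limit of $M$ consists of $R_1\cup R_2$ together with trees of positive degrees $d_1,\dots,d_r$. These trees are attached at the common zeros of the $P^i$, including those at infinity. We have $d=\deg R_1+\deg R_2+\sum d_l$.

As $x\notin Z_0$, the pairs $(R_1,R_2)$ have at most $\deg R_1+\deg R_2$ moduli. Once this pair is fixed, each attaching point contributes at most one more. If an attaching point moves, its general position maps outside $Z_0$. Its tree then has a nonconstant component through a point outside $Z_0$. Since $Z_0$ is adapted, that component has degree at least two. Hence each tree contributes at most $d_l-1$ moduli, and $\dim E\leq d-r$.

We conclude that $r=0$. The $R_i$ are therefore nonconstant, and each is general in a component of the space of maps through $x$. By induction both are free. Finally, a smoothing of a union of two free curves is free, so $M$ contains a free curve.
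\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:comparison}

A \emph{free tree} is a stable map of genus zero whose components are all free. The evaluation map on the stack of one-pointed free trees is smooth, and maps with irreducible domain are dense in each of its fibers \cite[II.7]{Kol96}. Let $\cR(X)$ be the set of connected components of its fiber over a geometric generic point of $X$, together with an element $0$. Attaching two trees to a contracted component, which carries the marked point, makes $\cR(X)$ a commutative monoid.

The absolute Galois group of the function field of $X$ acts on $\cR(X)$ by automorphisms. Its nonzero orbits correspond to the components of $\Mor(\PP^1,X)$ containing nonconstant free curves. The size of an orbit is the number of components of the general fiber of the evaluation map.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) was proved in Section \ref{sec:MBB}. In Theorem \ref{thm:MBB}, we may move the node to a general point and mark a contracted component inserted there. Thus each orbit in $\cR(X_b)$ of degree greater than $d_0$ contains a sum of two nonzero elements, and so consists of such sums. It follows that $\cR(X_b)$ and $\cR(X_\CC)$ are generated by their finitely many elements of degree at most $d_0$.

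Finitely generated commutative monoids are finitely presented, and their ideals are finitely generated \cite{Red}. The elements of $\cR(X_\CC)$ containing very free curves form an ideal. Choose $d_1\geq d_0$ bounding the degrees of a set of generators of this ideal and of a set of defining relations of $\cR(X_\CC)$.

A pointed free tree over a geometric generic point of $X_b$ lifts to the strict henselization of $\cX$ at that point. By smoothness, the component of the lift depends only on the component of the tree. This defines a homomorphism
\[
\ell_b:\cR(X_b)\to\cR(X_\CC)
\]
preserving numerical classes.

Free trees of degree at most $d_1$ form a stack of finite type. Over a dense open subset of $\cX$, the components of its fibers therefore form a finite \'etale cover. Shrink $B$ so that this open set meets every fiber, and so that the geometric monodromy group of the cover is the same on every fiber. We may also arrange that each very free component of degree at most $d_1$ contains very free curves in every fiber. Then $\ell_b$ is bijective in degrees at most $d_1$.

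The generators and relations of $\cR(X_\CC)$ now define a homomorphism to $\cR(X_b)$. It is inverse to $\ell_b$ on generators, so $\ell_b$ is an isomorphism. The Galois actions are determined by their effect on generators, so they have the same orbits. Finally, very freeness is preserved by lifting, and it is preserved by $\ell_b^{-1}$ by our choice of $d_1$.
\end{proof}

\begin{rem}\label{rem:cones}
After shrinking $B$, we have $H^1(\mathcal{O})=H^2(\mathcal{O})=0$ on every fiber. Hence specialization identifies the Picard groups. It also identifies the cones $\NE$ and $\Nef_1$. Indeed, on $X_\CC$ the cone $\NE$ is generated by finitely many curves and its dual by finitely many base point free divisors. Likewise, $\Nef_1$ is generated by finitely many covering families and its dual by finitely many effective divisors \cite{BCHM}. All of these generators spread out.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:threefolds}]
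By Tanaka's classification \cite{Tan23,Tan26}, the list of smooth Fano threefolds is the same in every characteristic. In particular $(-K_X)^3\leq64$, and some multiple of $-K_X$, independent of $X$ and $p$, is very ample. Thus all smooth Fano threefolds are geometric fibers of one smooth family of finite type over $\ZZ$.

By Noetherian induction, its base is a finite union of strata of two kinds: those lying over a single prime, and those over which Theorem \ref{thm:main} and Remark \ref{rem:cones} hold. We may also assume that a product decomposition of the geometric generic fiber of a stratum persists in all its fibers. Choose $p_0$ larger than all primes of the first kind. Then (1) is Theorem \ref{thm:main}(1). Statements (2) and (3) hold over $\CC$ by \cite[Theorem~1.1]{BJ}, and they transfer by Theorem \ref{thm:main}(2) and (3).
\end{proof}

\section{Counting Manin Components}\label{sec:count}

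By Theorem \ref{thm:main} and Remark \ref{rem:cones}, it suffices to prove Theorem \ref{thm:GMC} for $X=X_\CC$. Write $\cR=\cR(X)$, which we may compute at a very general point $x$. Let $r_1,\dots,r_l$ be its nonzero elements of degree at most $d_0$. The Galois action factors through a finite group $\Gamma$.

Call a curve class \emph{positive} if it meets every prime divisor positively. Let $\mathcal{T}\subset\cR$ be the set of $\Gamma$-fixed elements with positive class. The Manin components of an interior class are exactly the elements of $\mathcal{T}$ with that class.

The first part of the next lemma is a case of Koll\'ar's Lefschetz property \cite{Kol15}.

\begin{lem}\label{lem:lefschetz}
Let $\rho\in\mathcal{T}$. Then $\rho+r=\rho+gr\in\mathcal{T}$ for all $r\in\cR$ and $g\in\Gamma$. Moreover, some multiple of $\rho$ contains very free curves.
\end{lem}

\begin{proof}
Let $Y\to X$ be a Galois cover with group $\Gamma'$, \'etale over an open set $X^\circ$. Let $R$ be general in the component given by $\rho$, and let $H\subset\Gamma'$ be the image of $\pi_1(R^{-1}X^\circ)$. The pairs $(R,z)$ with $R$ general and $R(z)\in X^\circ$ form a fiber bundle with fiber $R^{-1}X^\circ$. Its fundamental group surjects onto $\Gamma'$, because the evaluation map has irreducible general fiber. Hence $H$ is normal.

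The curve $R$ splits completely in $Y/H$. By positivity and freeness, it also meets every component of the branch divisor transversely. Thus $Y/H\to X$ is unramified. Since $X$ is simply connected, $H=\Gamma'$. Now take $\Gamma'=\Gamma$. Sliding the attaching point of $r_i$ around loops in $R$ shows that $\rho+r_i=\rho+gr_i$, and the first assertion follows.

Chains of members of $\rho$ define a rational quotient of $X$ \cite[IV.4.13]{Kol96}. If it were not a point, the pullback of a general ample divisor would miss $R$. Hence two general points are joined by a free chain, and its smoothing is very free.
\end{proof}

\begin{rem}\label{rem:manin}
This proof shows that a general member of $\rho\in\mathcal{T}$ lifts to no generically finite cover of degree greater than one. Conversely, a free component with reducible general fiber factors through an $a$-cover \cite[Proposition~5.15]{LT19}. If its class is positive, this cover is not Galois. So for interior classes our Manin components are those of \cite{LT26}, where non-Galois $a$-covers count as exceptional. For threefolds they are also those of \cite{BJ}.
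\end{rem}

\begin{prop}\label{prop:graft}
Suppose $\rho\in\mathcal{T}$ contains very free curves.
\begin{enumerate}
\item For each $\gamma\in H_2(X,\ZZ)$, some $\gamma+m[\rho]$ with $m\geq0$ is the class of a free curve.
\item If $r,r'\in\cR$ are homologous, then $r+m\rho=r'+m\rho$ for some $m\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Call the very free curves in the component given by $\rho$ \emph{teeth}. They cover an open set $\Omega$, and their tangent directions span $T_X$ at each point of $\Omega$. By positivity, $X\setminus\Omega$ has codimension at least two. Hence $\Omega$ is simply connected and $\pi_2(\Omega)=H_2(X,\ZZ)$.

Let $f:\PP^1\to\Omega$ be holomorphic. Attach $m\gg0$ general teeth to its graph. The result is an unobstructed comb which smooths to a free curve \cite[Section~2]{GHS}. Subtracting $m\rho$ from its component gives an element $\operatorname{cl}(f)$ of the localization $\cR[-\rho]$, on which $\Gamma$ acts trivially. Attaching two sets of teeth at once shows that $\operatorname{cl}(f)$ does not depend on choices. The same definition applies to combs with handle $f$. This invariant is locally constant in families, and each tooth adds $\rho$ to it.

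Let $\sigma_\theta:\PP^1\to\Omega$, for $\theta\in[0,1]$, be a smooth family of $C^\infty$ maps which are holomorphic near $\infty$. For (1), take a constant family of class $\gamma$. For (2), take a homotopy between general members of $r$ and $r'$. We will perturb $\sigma_\theta$ to holomorphic maps by grafting teeth.

Choose holomorphic families of teeth $\varphi_i:O_i\times\PP^1\to\Omega$, for $1\leq i\leq I$, with $O_i\subset\Omega$ open and $\varphi_i(y,0)=y$. We require the vector fields $v_i=\partial_w\varphi_i(\cdot,0)$ to span $T_X$ along the image of $\sigma$. By a partition of unity, $u=\sigma_\theta$ solves an equation
\begin{equation}\label{eq:dbar}
\bar\partial u=\sum_ia_i(\theta,z)\,v_i(u)\,d\bar z.
\end{equation}
Here $a_i$ is smooth, has compact support in $\sigma^{-1}(O_i)\cap\{z\neq\infty\}$, and vanishes when $\sigma_\theta$ is holomorphic. A nonzero element of the dual of the cokernel of the linearization cannot vanish on an open set. So we may let the $a_i$ depend on a finite-dimensional parameter $c$ in such a way that the linearization in $(u,c)$ at $(\sigma_\theta,0)$ is surjective for all $\theta$.

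Place discs of radius $\epsilon$ at the points $z_j$ of the square lattice of mesh $3\epsilon$. Color them periodically, in equal proportions, by $i(j)\in\{1,\dots,I\}$. Let $\chi$ be a cutoff function supported in the unit disc and equal to $1$ near $0$. Put $\lambda_j=(9I/\pi)\epsilon^2a_{i(j)}(\theta,c,z_j)$. Given $u$ near $\sigma_\theta$, replace it on each disc with $\lambda_j\neq0$ by
\[
\Psi(u)(z)=\varphi_{i(j)}\Big(u(z),\ \frac{\lambda_j\,\chi((z-z_j)/\epsilon)}{z-z_j}\Big).
\]
By the chain rule, $\Psi(u)$ is holomorphic provided $u$ solves an equation of the form
\begin{equation}\label{eq:osc}
\bar\partial u=\sum_ig_i^\epsilon(z)\,a_i\,v_i(u)\,d\bar z+O(\epsilon).
\end{equation}
The error involves no derivatives of $u$, and it is $O(\epsilon)$ together with its derivatives in $(u,c)$. The function $g_i^\epsilon$ equals $-(9I/\pi)\chi_{\bar\zeta}/\zeta$, with $\zeta=(z-z_j)/\epsilon$, on the discs of color $i$, and it is zero elsewhere. Since $\int\chi_{\bar\zeta}/\zeta=-\pi$, these functions are uniformly bounded and converge weakly to $1$.

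Use holomorphic charts centered at $\sigma_\theta(z)$ which depend smoothly on $(\theta,z)$. Both equations then become semilinear. Choose right inverses of the linearization of \eqref{eq:dbar}, continuous in $\theta$. They map $L^4$ to $W^{1,4}$, and so map it compactly to the H\"older space $C^{1/4}$. Applying them turns \eqref{eq:osc} into a fixed point problem for $(u,c)$ on a small ball in $C^{1/4}$.

For \eqref{eq:dbar}, the corresponding map vanishes at the origin together with its derivative. Multiplication by $g_i^\epsilon-1$ followed by a right inverse tends to zero in operator norm on $C^{1/4}$. This is because bounded sets of $C^{1/4}$ are precompact in $C^0$ and the right inverse is compact. For small $\epsilon$ we therefore have a contraction, uniformly in $\theta$. Its fixed point $(u_\theta,c_\theta)$ is continuous in $\theta$. It equals $(\sigma_\theta,0)$ whenever $\sigma_\theta$ is holomorphic.

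Put $f_\theta=\Psi(u_\theta)$, and let $m(\theta)$ be the number of nonzero $\lambda_j$. Then $f_\theta$ is holomorphic of class $[\sigma_\theta]+m(\theta)[\rho]$. Attaching further teeth proves (1). When some $\lambda_j$ tends to zero, the curve acquires the node of $(z-z_j)w=\lambda_j$ and splits off exactly one tooth. Hence $\operatorname{cl}(f_\theta)-m(\theta)\rho$ is locally constant in $\theta$. Comparing $\theta=0$ with $\theta=1$ proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GMC}]
Call $J\subset\{1,\dots,l\}$ positive if $\sum_{i\in J}[r_i]$ is positive. For such $J$, Lemma \ref{lem:lefschetz} shows that a multiple $\rho_J$ of $\sum_{i\in J}\sum_{g\in\Gamma}gr_i$ satisfies the hypothesis of Proposition \ref{prop:graft}. It acts on $\mathcal{T}$ as a multiple of $\sum_{i\in J}r_i$.

We first show that the cone $\mathcal{C}$ spanned by the $[r_i]$ equals $\Nef_1(X)$. Suppose a positive class $\beta\in\mathcal{C}$ lies in the kernel of a nonzero functional $\phi$ which is nonnegative on $\mathcal{C}$. Then $J=\{i:\phi(r_i)=0\}$ is positive. Proposition \ref{prop:graft}(1) gives $\phi\geq0$ on all of $H_2(X,\ZZ)$, which is impossible. So every positive class in $\mathcal{C}$ is interior to $\mathcal{C}$. Free curves pass through every point of $X$ in every direction, so $\sum_i[r_i]$ is positive. Thus $\mathcal{C}$ meets the interior of $\Nef_1(X)$ in a nonempty subset which is open and closed. This proves $\mathcal{C}=\Nef_1(X)$.

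Let $H^+\subset H_2(X,\ZZ)$ be the set of nef classes. Then $\QQ[\mathcal{T}]$ and $\QQ[H^+]$ are modules over $\QQ[y_1,\dots,y_l]$, where $y_i$ acts by adding $r_i$. Both are graded by numerical classes. The first is finitely generated because $\mathcal{T}$ is an ideal, and the second by Gordan's Lemma. Let $\mathcal{K}$ be the direct sum of the kernel and cokernel of $\QQ[\mathcal{T}]\to\QQ[H^+]$. By Proposition \ref{prop:graft}, there is an $m$ such that $\prod_{i\in J}y_i^m$ annihilates $\mathcal{K}$ for every positive $J$.

Choose $\tau$ interior to $\Nef_1(X)$ so that $\tau-\alpha_0-\sum n_i[r_i]$ is interior whenever $\alpha_0$ is the degree of a generator of $\mathcal{K}$ and $0\leq n_i<m$. Suppose a monomial $\prod y_i^{n_i}$ carries a generator into a degree $\alpha\in\tau+\Nef_1(X)$. Then $J=\{i:n_i\geq m\}$ is positive, so the product is zero. Hence $\mathcal{K}$ vanishes in degree $\alpha$.

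The Manin components of class $\alpha$ are therefore in bijection with the lifts of $\alpha$ to $H_2(X,\ZZ)$. Their number is $|H_2(X,\ZZ)_{\mathrm{tors}}|=|H^3(X,\ZZ)_{\mathrm{tors}}|=|\Br(X)|$.
\end{proof}

\begin{thebibliography}{BLRT23}

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BJ22]{BJ} A.~Burke and E.~Jovinelly, \emph{Geometric Manin's Conjecture for Fano 3-folds}, arXiv:2209.05517.

\bibitem[BLRT22]{BLRT22} R.~Beheshti, B.~Lehmann, E.~Riedl, and S.~Tanimoto, \emph{Moduli spaces of rational curves on Fano threefolds}, Adv. Math. 408 (2022).

\bibitem[BLRT23]{BLRT23} R.~Beheshti, B.~Lehmann, E.~Riedl, and S.~Tanimoto, \emph{Rational curves on del Pezzo surfaces in positive characteristic}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

\bibitem[BS23]{BS} T.~Browning and W.~Sawin, \emph{Free rational curves on low degree hypersurfaces and the circle method}, Algebra Number Theory 17 (2023).

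\bibitem[DGX26]{DGX} Y.-H.~Du, B.~Guo, and S.-Y.~Xie, \emph{Algebraic approximation and Oka maps for rationally connected fibrations}, arXiv:2609.11883.

\bibitem[Don93]{Don} S.~Donaldson, \emph{The approximation of instantons}, Geom. Funct. Anal. 3 (1993).

\bibitem[Dri02]{Dri} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[For17]{For} F.~Forstneri\v{c}, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem[GHS03]{GHS} T.~Graber, J.~Harris, and J.~Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Gou12]{Gou} A.~Gournay, \emph{A Runge approximation theorem for pseudo-holomorphic maps}, Geom. Funct. Anal. 22 (2012).

\bibitem[HRS04]{HRS} J.~Harris, M.~Roth, and J.~Starr, \emph{Rational curves on hypersurfaces of low degree}, J. Reine Angew. Math. 571 (2004).

\bibitem[HW26]{HW} W.~Hu and P.~Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

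\bibitem[Kit26]{Kit} N.~Kitagawa, \emph{Rational curves on cubic hypersurfaces in positive characteristic}, arXiv:2604.26556.

\bibitem[Kol96]{Kol96} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol15]{Kol15} J.~Koll\'ar, \emph{The Lefschetz property for families of curves}, Contemp. Math. 654 (2015).

\bibitem[LT19]{LT19} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. 155 (2019).

\bibitem[LT21]{LT22} B.~Lehmann and S.~Tanimoto, \emph{Classifying sections of del Pezzo fibrations, II}, arXiv:2107.04723.

\bibitem[LT26]{LT26} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem[R\'ed65]{Red} L.~R\'edei, \emph{The theory of finitely generated commutative semigroups}, Pergamon, 1965.

\bibitem[Tan23]{Tan23} H.~Tanaka, \emph{Fano threefolds in positive characteristic I--IV} (Part III with M.~Asai), arXiv:2308.08121, 2308.08122, 2308.08124, 2308.08127.

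\bibitem[Tan26]{Tan26} H.~Tanaka, \emph{105 families of Fano threefolds in positive characteristic}, arXiv:2609.27942.

\bibitem[Tes09]{Testa} D.~Testa, \emph{The irreducibility of the spaces of rational curves on del Pezzo surfaces}, J. Algebraic Geom. 18 (2009).

\bibitem[Tou72]{Tou} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem[TX26]{TX} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\end{thebibliography}

\end{document}
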